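\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\ovt}{\mathbin{\bar\otimes}}

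\begin{document}

\title{A coupling approach to regular subalgebras of group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L10; Secondary 22D25, 20E06}
\keywords{Regular subalgebras, Invariant von Neumann subalgebras rigidity, Crossed products, Von Neumann couplings}

\begin{abstract}
The ISR property of a group $G$ describes the von Neumann subalgebras of $L(G)$ that are normalized by $G$. We prove an intrinsic version, in which the normalizing unitaries are arbitrary. For a class of groups containing the doubles of $PSL_n(\Z)$, $n\geq3$, along the stabilizer of a line, every regular von Neumann subalgebra of $L(G)$ is commensurable with $L(K)$ for a normal subgroup $K$. Moreover, every decomposition $L(G)=B\rtimes\Lambda$ comes, up to finite groups, from a quotient of $G$. Every countable group is a quotient of a group in this class.
\end{abstract}

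\maketitle

\section{Introduction}

A countable group $G$ has the invariant von Neumann subalgebras rigidity property (ISR property) \cite{aj} if the algebras $L(K)$, $K\lhd G$, are the only von Neumann subalgebras of $L(G)$ normalized by $G$. This is now known for many groups, including higher rank lattices \cite{kp}, acylindrically hyperbolic groups with trivial amenable radical \cite{cds}, approximately finite groups \cite{dj} and mixed identity-free groups \cite{akp}.

The ISR property refers to the copy of $G$ inside $L(G)$, so it is not a property of the factor. The intrinsic counterpart of a normal subgroup is a \emph{regular} subalgebra, one whose unitary normalizer generates the factor. Dudko and Jiang \cite{dj} motivate the study of invariant subalgebras partly as a model for Cartan subalgebras, which are regular. Behind this lies a much stronger question:
\begin{center}
\emph{Does every regular subalgebra of $L(G)$ come from a normal subgroup?}
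\end{center}
A positive answer describes at once the Cartan subalgebras, the tensor factors and the coefficient algebras of all crossed product decompositions of $L(G)$.

In this paper we answer the question positively for a class of groups with many normal subgroups. Some flexibility is unavoidable, because unitary conjugates of $L(K)$, matrix subalgebras and their commutants are all regular. We call $A,B\subset M$ \emph{commensurable} if $L^2(M)$ contains a non-zero $A$-$B$-subbimodule of finite von Neumann dimension both over $A$ and over $B$.

Fix $n\geq3$. Let $\Gamma_1,\Gamma_2$ be two copies of $\Gamma=PGL_n(\Q)$ and let $\Sigma<\Gamma$ be the stabilizer of a point of $\PP^{n-1}(\Q)$. Put $\GG=\Gamma_1*_\Sigma\Gamma_2$. We denote by $\cC_n$ the class of subgroups $G<\GG$ all of whose vertex stabilizers in the Bass--Serre tree are arithmetic, that is, commensurable with $PGL_n(\Z)$. The basic example is the finitely presented group
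\[
G_0=PSL_n(\Z)*_{\Sigma\cap PSL_n(\Z)}PSL_n(\Z),
\]
which for $n=3$ is one of Kida's measure equivalence rigid amalgams \cite{kida}. Every countable group is a quotient of a member of $\cC_n$ (Proposition \ref{prop: examples}).

\begin{thma}[Theorem \ref{thm: regular}]
Let $G\in\cC_n$. Every regular von Neumann subalgebra of $L(G)$ is commensurable with $L(K)$ for a normal subgroup $K\lhd G$. The subgroup $K$ is unique up to commensurability.
\end{thma}

For crossed products the conclusion is more precise. No assumption is made on the action, and cocycle actions are allowed.

\begin{thma}[Theorems \ref{thm: crossed} and \ref{thm: taut}]
Let $G\in\cC_n$ and $L(G)=B\rtimes\Lambda$. Then a finite index subgroup of $\Lambda$, modulo a finite normal subgroup, is a quotient of $G$.

If $B$ is a factor and $\Lambda$ has no non-trivial finite normal subgroup, then $\Lambda\cong G/K$ and $B$ is unitarily conjugate to $L(K)$ for some $K\lhd G$.
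\end{thma}

Thus the factor $L(G)$ remembers the quotients of $G$ together with their kernels. The case $B=\C$ says that $G$ is W$^*$-superrigid. The ISR property alone gives nothing of this kind. For instance, $F_2$ has the ISR property, but $L(F_2)\cong L(\Z^2*\Z)$ and $\Z^2*\Z$ is not a quotient of $F_2$.

The closest earlier results treat the two extremes of Theorem B. W$^*$-superrigid groups were discovered by Ioana, Popa and Vaes \cite{ipv}. Superrigid amalgams were found in \cite{ci,cdd}, and property (T) lattices are treated in the recent preprint \cite{oai}. At the other extreme, Fern\'andez Quero, Ioana and Tan \cite{fit} constructed II$_1$ factors with no non-trivial crossed product decomposition. We know of no earlier classification of the regular subalgebras of a group factor that has a rich supply of them.

The proof has two parts. First, a decomposition $L(G)=B\rtimes\Lambda$ produces a von Neumann coupling of $G$ with itself, in the sense of Ishan, Peterson and Ruth \cite{ipr}. We show that if all such couplings are standard, then $B$ comes from a normal subgroup. The model for this step is Furman's method in measure equivalence \cite{furman}.

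Second, we show that all couplings are standard when $G\in\cC_n$. The outline follows Kida \cite{kida}, but a coupling now gives only a \emph{quantum} permutation of the Bass--Serre tree. It has to be proved classical. We do this with a quantum version of the fundamental theorem of projective geometry. The passage from crossed products to arbitrary regular subalgebras rests on the structure theory of amalgamated free products \cite{ipp,ioana,vaes}.

Section \ref{sec: prelim} collects preliminaries. The first part of the proof occupies Section \ref{sec: taut} and the second occupies Section \ref{sec: amalgams}. Theorem A is proved in Section \ref{sec: regular}, and Section \ref{sec: questions} lists some questions.

\section{Preliminaries}\label{sec: prelim}

Groups are countable and von Neumann algebras have separable predual. We write $u_g$ for the canonical unitaries of $L(G)$, $\rho$ for the right regular representation, and $\cN_M(B)$ for the unitary normalizer of $B\subset M$. The pointwise stabilizer in $G$ of points $x_1,\dots,x_k$ is $G_{x_1,\dots,x_k}$. A \emph{partition of unity} is a family of projections with sum $1$.

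\subsection{Regular subalgebras and crossed products}

We write $M=B\rtimes\Lambda$ if there are unitaries $v_\lambda\in\cN_M(B)$, $\lambda\in\Lambda$, with
\[
v_e=1,\qquad v_\lambda v_\mu\in v_{\lambda\mu}B,\qquad L^2(M)=\bigoplus_{\lambda\in\Lambda}v_\lambda L^2(B).
\]
If $B$ is regular and $B'\cap M=\C$, this holds with $\Lambda=\cN_M(B)/\mathcal U(B)$, the \emph{Weyl group} of $B$. Indeed, $u^*E_B(u)\in B'\cap M$ for $u\in\cN_M(B)$, so either $u\in B$ or $E_B(u)=0$.

\begin{lemma}\label{lem: regular}
Let $B$ be a regular subalgebra of a II$_1$ factor $M$.
\begin{itemize}
\item[(1)] $B'\cap M$ is regular, and $B$ is either diffuse or finite dimensional.
\item[(2)] If $B'\cap M$ is finite dimensional, then $B$ is contained in a regular subfactor $B_2$ with $B_2'\cap M=\C$ that is finitely generated as a left and as a right $B$-module.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The group $\cN_M(B)$ normalizes $Q=B'\cap M$. It acts ergodically on the centers of $B$ and $Q$, since $M$ is a factor. So if $B$ is not diffuse, it is atomic and its minimal central projections all have the same trace. Hence it is finite dimensional.

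(2) Let $z_1,\dots,z_k$ be the minimal central projections of $Q$. Choose $n_i\in\cN_M(B)$ with $n_iz_1n_i^*=z_i$, and put $w_i=n_iz_1$ and $B_1=B\vee Q$. The algebra $B_1z_1$ has trivial relative commutant in $z_1Mz_1$. It is regular there, because for $u\in\cN_M(B)$ the element $z_1uz_1$ is zero or a unitary normalizing it. Take
\[
B_2=\sum_{i,j}w_iB_1w_j^*=\sum_{i,j}Bw_iQw_j^*=\sum_{i,j}w_iQw_j^*B.
\]
The inclusion $B_2\subset M$ is the inclusion $B_1z_1\subset z_1Mz_1$ tensored with $M_k(\C)$.
\end{proof}

\subsection{Amalgamated free products}

We use Popa's intertwining relation \cite{popa}. For $A\subset zMz$ and $D\subset M$, we have $A\prec D$ if and only if there are $\varepsilon>0$ and finitely many $x_j,y_j\in M$ with
\[
\sum_j\|E_D(x_juy_j)\|_2^2\geq\varepsilon\qquad\text{for all }u\in\mathcal U(A).
\]
The algebra $A$ is \emph{amenable relative to} $D$ if $z\langle M,e_D\rangle z$ has an $A$-central state extending the normalized trace of $zMz$. There is a largest projection $z'$ in the center of $A'\cap zMz$ for which $Az'$ is amenable relative to $D$.

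We need the following three known results.

\begin{theorem}\label{thm: afp}
Let $M=M_1*_DM_2$ be a tracial amalgamated free product, $z\in M$ a non-zero projection, and $A\subset zMz$ a von Neumann subalgebra.
\begin{itemize}
\item[(1)] If $A$ is generated by a unitary representation of a group with property {\rm(T)}, then $A\prec M_i$ for some $i$ \cite{ipp}; see also \cite[Theorem 3.1]{vaes}.
\item[(2)] If $A$ is amenable relative to $D$, then $A\prec D$, or $\cN_{zMz}(A)''\prec M_i$ for some $i$, or $\cN_{zMz}(A)''$ is amenable relative to $D$ \cite[Theorem A]{vaes}.
\item[(3)] In general, $A\prec M_i$ for some $i$, or $A'\cap zMz\prec M_i$ for some $i$, or $Az'$ is amenable relative to $D$ for a non-zero projection $z'$ in the center of $A'\cap zMz$ \cite[Section 6]{ioana}, following \cite{ch}.
\end{itemize}
\end{theorem}

\subsection{Couplings}

A \emph{fundamental domain} for an action $\beta$ of a group $H$ on a von Neumann algebra is a projection $f$ with $\sum_{h\in H}\beta_h(f)=1$. The following is the inner case of the notion introduced in \cite{ipr}.

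\begin{definition}
A \emph{coupling} of $G$ is a von Neumann algebra $\cM$, with a faithful normal semifinite trace $\Tr$ and two commuting homomorphisms $a,b:G\to\mathcal U(\cM)$, such that each of the actions $\alpha=\Ad a$ and $\beta=\Ad b$ has a fundamental domain of finite trace.
\end{definition}

The definition is symmetric in $\alpha$ and $\beta$, so everything below has a mirror version. Fix a fundamental domain $f$ for $\beta$ and put $N=f\cM f$. The matrix units $b_g^*fb_h$ give an identification
\begin{equation}\label{eq: standard}
\cM=B(\ell^2G)\ovt N,\qquad b_g=\rho_g\otimes1,\qquad \cM^{\beta}=L(G)\ovt N.
\end{equation}
In particular $a_g\in L(G)\ovt N$.

Let $H<G$. Sums of translates of $f$ give fundamental domains for $\beta|_H$. If $f_H,f_H'$ are two fundamental domains for $\beta|_H$ and $x\in\cM^{\beta(H)}$, then
\[
\|xf_H\|_2^2=\sum_{h\in H}\|\beta_h(f_H')xf_H\|_2^2=\sum_{h\in H}\|f_H'x\beta_h(f_H)\|_2^2=\|x^*f_H'\|_2^2 .
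\]
So $\Tr_H(c)=\Tr(f_Hcf_H)$ is a faithful normal trace on $\cM^{\beta(H)}$. It does not depend on $f_H$, and hence it is $\alpha$-invariant. For $H'<H$ and positive $c\in\cM^{\beta(H')}$ we have
\begin{equation}\label{eq: induce}
\Tr_{H'}(c)=\Tr_H\Big(\sum_{h\in H/H'}\beta_h(c)\Big),
\end{equation}
because $\sum_{h\in H/H'}\beta_h^{-1}(f_H)$ is a fundamental domain for $H'$.

A \emph{$\beta$-family} on a $G$-set $X$ is a family $(c_x)_{x\in X}$ of positive elements of $\cM$ with $\beta_g(c_x)=c_{gx}$ and $\sum_xc_x\leq1$. If $c^1,\dots,c^k$ are $\beta$-families, then the elements $|c^1_{x_1}\cdots c^k_{x_k}|^2$ form a $\beta$-family on $X^k$. So \eqref{eq: induce} gives
\begin{equation}\label{eq: finite}
\Tr_{G_x}(c_x)\leq\Tr(f),\qquad
\Tr_{G_{x_1,\dots,x_k}}\big(|c^1_{x_1}\cdots c^k_{x_k}|^2\big)\leq\Tr(f).
\end{equation}

\begin{lemma}\label{lem: transport}
Let $S,H<G$. Let $x\in\cM$ be fixed by $\alpha(S)$ and $\beta(H)$, with $\Tr_H(x^*x)<\infty$. Let $(d_y)_{y\in Y}$ be an $\alpha$-family of $\beta(H)$-fixed elements. Then $xd_y=0$ whenever the orbit $Sy$ is infinite.
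\end{lemma}

\begin{proof}
The function $y\mapsto\Tr_H(xd_yx^*)$ is summable and $S$-invariant.
\end{proof}

\section{Taut groups and their crossed product decompositions}\label{sec: taut}

The next definition is the von Neumann algebraic analogue of coupling rigidity \cite{furman,kida}. We borrow the name from \cite{bfs}.

\begin{definition}
A group $G\neq\{e\}$ is \emph{taut} if there is a countable group $\widetilde G\supset G$ with the following properties.
\begin{itemize}
\item[(i)] Every non-trivial element of $\widetilde G$ has infinitely many $G$-conjugates.
\item[(ii)] Every coupling of $G$ contains a partition of unity $(P_\gamma)_{\gamma\in\widetilde G}$ with $\alpha_g\beta_h(P_\gamma)=P_{g\gamma h^{-1}}$ for all $g,h\in G$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm: crossed}
Let $G$ be taut and $M=L(G)=B\rtimes\Lambda$.
\begin{itemize}
\item[(1)] There are $K\lhd G$, a finite index subgroup $\Lambda_0<\Lambda$ and a finite subgroup $F\lhd\Lambda_0$ such that $B$ is commensurable with $L(K)$ and $G/K\cong\Lambda_0/F$.
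\item[(2)] Suppose that $B$ is a factor and $\Lambda$ has no non-trivial finite normal subgroup. Then there are a surjective homomorphism $\varphi:G\to\Lambda$ and a unitary $w\in M$ with $w^*u_gw\in v_{\varphi(g)}B$ for all $g$. In particular $wBw^*=L(\ker\varphi)$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: the coupling.} Let $M_1=\langle M,e_B\rangle=(JBJ)'$ be the basic construction on $L^2(M)$, with its trace $\Tr_1(xe_By)=\tau(xy)$. The formula $\sigma_\lambda=\Ad(Jv_\lambda J)$ defines a trace preserving action of $\Lambda$ on $M_1$ with fixed point algebra $M$. The projections $\sigma_\lambda(e_B)=v_\lambda^*e_Bv_\lambda$ form a partition of unity. Also $\Tr_1(y)=\tau\big(\sum_\lambda\sigma_\lambda(y)\big)$ for $y\geq0$.

Put $\cH=L^2(M_1,\Tr_1)$. The vectors $u_g\sigma_\lambda(e_B)$ form an orthonormal basis of $\cH$, and so do their adjoints. Let $\cM$ be the commutant of the unitary representation $\sigma$ on $\cH$. In the first basis $\cM=B(\ell^2G)\ovt\rho(\Lambda)''$, and we give it the corresponding trace $\Tr$.

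Put $a_g\xi=u_g\xi$ and $b_g\xi=\xi u_g^*$. The projection onto the closed span of the $\sigma_\lambda(e_B)$ has trace $1$ and is a fundamental domain for both $\alpha$ and $\beta$. So $\cM$ is a coupling. Tautness gives a decomposition into $\sigma$-invariant subspaces $\cH_\gamma=P_\gamma\cH$ with
\[
\cH=\bigoplus_{\gamma\in\widetilde G}\cH_\gamma,\qquad u_g\cH_\gamma u_h=\cH_{g\gamma h}.
\]

\emph{Step 2: homogeneous vectors are bounded.} Let $\xi\in\cH_\gamma$. Then $\langle u_g\xi,\xi\rangle=0$ for $g\neq e$, so $\langle x\xi,\xi\rangle=\tau(x)\|\xi\|_2^2$ for $x\in M$. By normality, every positive $y\in M_1$ satisfies
\[
\sum_\lambda\Tr_1\big(\sigma_\lambda(\xi\xi^*)y\big)=\Big\langle\sum_\lambda\sigma_\lambda(y)\xi,\xi\Big\rangle=\|\xi\|_2^2\Tr_1(y).
\]
Hence $\xi\in M_1$ and
\begin{equation}\label{eq: bounded}
\sum_{\lambda\in\Lambda}\sigma_\lambda(\xi\xi^*)=\|\xi\|_2^2\,1,\qquad \|\xi\|\leq\|\xi\|_2 .
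\end{equation}

\emph{Step 3: $\cH_\gamma^*\cH_\gamma\subset\cH_e$.} By \eqref{eq: bounded} and polarization, the formula
\[
R_\gamma(\bar\xi\otimes\eta)=\sum_{\lambda}\xi^*\sigma_\lambda(\eta)\otimes\delta_\lambda
\]
defines an isometry $R_\gamma:\overline{\cH_\gamma}\otimes\cH_\gamma\to\cH\otimes\ell^2\Lambda$.

For $\delta\in\widetilde G$, the operator $R_\gamma^*(P_\delta\otimes1)R_\gamma$ commutes with $\Lambda\times\Lambda$. So it lies in $\overline{\cM}\ovt\cM$. Let $m(\gamma,\delta)$ be its trace. Then $\sum_\delta m(\gamma,\delta)=\Tr(P_\gamma)^2$. Conjugating by the unitary $\xi\mapsto u_g\xi u_h$ of $\cM$ in both variables gives
\[
m(g\gamma h,h^{-1}\delta h)=m(\gamma,\delta),\qquad g,h\in G.
\]
The sum of the $P_\gamma$ over representatives of $G\backslash\widetilde G$ is a fundamental domain for $\alpha$, so it has trace $1$. Therefore $\delta\mapsto\sum_{\gamma\in G\backslash\widetilde G}m(\gamma,\delta)$ is summable and invariant under conjugation by $G$. By (i) it vanishes for $\delta\neq e$. This proves the claim.

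\emph{Step 4: a projection of finite trace.} By Step 3, $\cH_e\neq0$ and $D=\operatorname{span}\cH_e^*\cH_e$ is a non-zero $*$-algebra contained in $\cH_e$. It is invariant under $\sigma$ and under every $\Ad u_g$. Let $\cD\subset M_1$ be its weak closure. By Kaplansky's density theorem, $\cD D\cD\subset\cH_e$.

Take a non-zero spectral projection $p$ of a positive element of $D$, corresponding to an interval bounded away from $0$. Then $\Tr_1(p)<\infty$. All projections of $p\cD p$ lie in $\cH_e$, so by \eqref{eq: bounded} the non-zero ones have trace at least $1$. After shrinking $p$, we may thus assume that it is minimal in $\cD$.

Let $z$ be the central support of $p$ in $\cD$, so that $\cD z\cong B(E)$ for a Hilbert space $E$. Let $F$ be the stabilizer of $z$ in $\Lambda$. Every minimal projection $p'$ of $\cD z$ lies in $\cH_e$ and has the same trace as $p$. So \eqref{eq: bounded} gives
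\begin{equation}\label{eq: orbit}
\sum_{\lambda\in\Lambda/F}\sigma_\lambda(z)=1,\qquad \sum_{\lambda\in F}\sigma_\lambda(p')=\Tr_1(p)\,z .
\end{equation}
The action of $F$ on $B(E)$ comes from a projective representation $\pi$. The second identity says that
\[
\sum_{\lambda\in F}|\langle\pi(\lambda)\xi,\eta\rangle|^2=\Tr_1(p)\|\xi\|^2\|\eta\|^2,\qquad \xi,\eta\in E .
\]
So $\pi$ is irreducible and is contained in a twisted regular representation of $F$. The latter generates a finite von Neumann algebra, whence $\dim E<\infty$. Taking traces in the second identity of \eqref{eq: orbit}, we get
\[
|F|=\Tr_1(p)\dim E=\Tr_1(z)<\infty .
\]
(Arguments of this type are familiar for ergodic coactions, see \cite{dc}.)

\emph{Step 5: proof of {\rm(1)}.} The minimal central projections of $\cD$ form the $\Lambda$-set $\Lambda/F$. The automorphisms $\Ad u_g$ permute them and commute with $\sigma$. Hence there is a homomorphism $\varphi:G\to N_\Lambda(F)/F$ with
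\[
u_gzu_g^*=\sigma_{\varphi(g)}^{-1}(z).
\]
Put $K=\ker\varphi$. Then $zL^2(M)$ is an $L(K)$-$B$-bimodule of dimension $\Tr_1(z)=|F|$ over $B$. The projections $u_g^*zu_g$, $g\in K\backslash G$, are mutually orthogonal. So its dimension over $L(K)$ is
\[
\sum_{g\in K\backslash G}\langle z\delta_g,\delta_g\rangle=\sum_{g\in K\backslash G}\langle u_g^*zu_g\delta_e,\delta_e\rangle\leq1 .
\]
Thus $B$ and $L(K)$ are commensurable.

Let $\Lambda_0<N_\Lambda(F)$ be the preimage of $\varphi(G)$. There are $[\Lambda:\Lambda_0]$ orbits of $G$ on $\Lambda/F$. Summing the projections in each orbit gives mutually orthogonal projections in $M'=JMJ$. They are conjugate under the unitaries $Jv_\lambda J$, so there are only finitely many. Hence $[\Lambda:\Lambda_0]<\infty$.

\emph{Step 6: proof of {\rm(2)}.} The finite group $F$ has finitely many conjugates, so its normal closure is finite by Dietzmann's lemma. Hence $F=\{e\}$ and $\Tr_1(z)=1=\Tr_1(e_B)$.

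Since $M_1$ is a factor, there is $y\in M_1$ with $y^*y=e_B$ and $yy^*=z$. By \eqref{eq: orbit}, $w=\sum_\lambda\sigma_\lambda(y)$ is a $\sigma$-invariant unitary. So $w\in M$, and $we_Bw^*=z$. It follows that $w^*u_gw$ conjugates $e_B$ to $\sigma_{\varphi(g)}^{-1}(e_B)$, which is the projection onto $v_{\varphi(g)}L^2(B)$. Thus $w^*u_gw\in v_{\varphi(g)}B$. These unitaries span $L^2(M)$, so $\varphi$ is onto and $wBw^*=L(K)$.
\end{proof}

The hypothesis on $\Lambda$ in (2) cannot be dropped. Any decomposition $M=M_2(\C)\otimes B$ gives $M=B\rtimes(\Z/2)^2$.

\section{Amalgams of arithmetic groups}\label{sec: amalgams}

The main result of this section is the following.

\begin{theorem}\label{thm: taut}
Every group in $\cC_n$ is taut.
\end{theorem}

\subsection{The groups}

Let $V$ be the vertex set of the Bass--Serre tree of $\GG$, and let $\Lk(v)$ be the set of neighbours of $v$. Let $\widetilde G=\GG\rtimes\Z/2$, where $\Z/2$ exchanges $\Gamma_1$ and $\Gamma_2$. This group is transitive on $V$.

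The stabilizer of $v$ in $\widetilde G$ is a copy of $\Gamma$, and $\Lk(v)=\Gamma/\Sigma$ is a projective space $\PP^{n-1}(\Q)$. By the fundamental theorem of projective geometry, each collineation $\Lk(v)\to\Lk(w)$ is induced by a unique element of $\widetilde G$ sending $v$ to $w$.

\begin{proposition}\label{prop: examples}
The class $\cC_n$ contains $G_0$ and its finite index subgroups. Every countable group is a quotient of a group in $\cC_n$, and every finitely generated group is a quotient of a finite index subgroup of $G_0$.
\end{proposition}

\begin{proof}
The group $PSL_n(\Z)$ is transitive on $\PP^{n-1}(\Q)$. So the inclusion $G_0<\GG$ identifies the two Bass--Serre trees, and $G_0\in\cC_n$. The class is closed under passing to finite index subgroups.

Let $G_1$ be the kernel of the map $G_0\to SL_n(\mathbb F_2)$ given by reduction modulo $2$ on both factors. The quotient of the tree by $G_1$ has two vertices and $2^n-1$ edges. Hence $G_1$ maps onto a free group of rank $2^n-2$, and all its vertex stabilizers lie in the kernel. The preimage of any subgroup of this free group belongs to $\cC_n$. Now take a subgroup of infinite rank, or a finite index subgroup of large rank.
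\end{proof}

From now on fix $G\in\cC_n$. Each $G_v$ has property (T) and contains a non-trivial power of every unipotent element of the copy of $\Gamma$ fixing $v$.

\begin{lemma}\label{lem: orbits}
Let $v\in V$.
\begin{itemize}
\item[(1)] Let $x_1,\dots,x_k,y\in\Lk(v)$, $k\geq0$. The $G_{v,x_1,\dots,x_k}$-orbit of $y$ is finite if and only if $y$ lies in the projective span of the $x_i$.
\item[(2)] The only vertex with a finite $G_v$-orbit is $v$. If $v'\in\Lk(v)$, the only vertices with a finite $G_{v,v'}$-orbit are $v$ and $v'$.
\item[(3)] If $v'\in\Lk(v)$, every non-trivial element of $\widetilde G_v$ has infinitely many $G_{v,v'}$-conjugates. Every non-trivial element of $\widetilde G$ has infinitely many $G_v$-conjugates.
\item[(4)] The orbit $Gv$ contains a finite set with trivial pointwise stabilizer.
\end{itemize}
\end{lemma}

\begin{proof}
(1) A matrix in $GL_n(\Z)$ acts by $\pm1$ on each rational line that it preserves. So a finite index subgroup of $G_{v,x_1,\dots,x_k}$ fixes the span pointwise. If $y$ is outside the span, some transvection fixes the span pointwise and has an infinite orbit through $y$. A power of it lies in $G_v$.

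(2) If another vertex had a finite orbit, so would the first vertex on the path to it from $v$, respectively from the edge $\{v,v'\}$. This contradicts (1) with $k=0$, respectively $k=1$.

(3) Choose coordinates in which $v'=[e_1]$, and let $E_{ij}$ be the matrix units. Let $\delta\in\widetilde G_v$ centralize a finite index subgroup of $G_{v,v'}$. Then $\delta$ commutes with a non-trivial power of $1+E_{ij}$ whenever $j\neq1$ and $i\neq j$. Comparing eigenvalues, we see that a lift of $\delta$ to $GL_n(\Q)$ commutes with these $E_{ij}$. Since $n\geq3$, the lift is scalar. For the second assertion, an element centralizing a finite index subgroup of $G_v$ fixes $v$ by (2), and the first assertion applies.

(4) Let $v'\in\Lk(v)$. The set $G_{v'}v$ is Zariski dense in $\Lk(v')$, so it contains a projective frame. An element fixing this frame fixes $v'$ and is trivial.
\end{proof}

\subsection{Quantum collineations}

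A \emph{magic unitary} is a matrix of projections whose rows and columns are partitions of unity. We will use twice the following observation, which is standard for graphs without quadrangles \cite{schmidt}.

\begin{lemma}\label{lem: commute}
Let $(e_i)$ and $(f_j)$ be partitions of unity. Suppose that for $i\neq i'$ there is at most one $j$ with $e_if_j\neq0$ and $e_{i'}f_j\neq0$. Then all $e_i$ and $f_j$ commute.
\end{lemma}

\begin{proof}
For $i\neq i'$, the sum $\sum_je_if_je_{i'}=0$ has at most one non-zero term, so all its terms vanish. Hence $e_if_j=e_if_je_i$ is self-adjoint.
\end{proof}

We write $x_1x_2$ for the line through distinct points $x_1,x_2$.

\begin{proposition}\label{prop: ftpg}
Let $\PP,\PP'$ be copies of $\PP^{n-1}(\Q)$, $n\geq3$, and let $(q_{xy})_{x\in\PP,y\in\PP'}$ be a magic unitary. Suppose that for $x_1\neq x_2$ and $y_1\neq y_2$,
\begin{equation}\label{eq: collinear}
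q_{x_1y_1}q_{x_2y_2}q_{xy}\neq0\quad\Longrightarrow\quad\big(x\in x_1x_2\iff y\in y_1y_2\big).
\end{equation}
Then all the $q_{xy}$ commute.
\end{proposition}

\begin{proof}
\emph{Step 1: lines.} For lines $\ell\subset\PP$ and $\ell'\subset\PP'$ put
\[
q_{x\ell'}=\sum_{y\in\ell'}q_{xy},\qquad q_{\ell y}=\sum_{x\in\ell}q_{xy},\qquad
e_{\ell\ell'}=\bigwedge_{x\in\ell}q_{x\ell'}\wedge\bigwedge_{y\in\ell'}q_{\ell y}.
\]
By definition, $q_{xy}e_{\ell\ell'}=0$ if exactly one of the relations $x\in\ell$, $y\in\ell'$ holds. By \eqref{eq: collinear},
\begin{equation}\label{eq: line}
q_{x_1y_1}q_{x_2y_2}=q_{x_1y_1}q_{x_2y_2}\,e_{x_1x_2,\,y_1y_2}\qquad(x_1\neq x_2,\ y_1\neq y_2).
\end{equation}

Fix $\ell$. The projection $e_{\ell\ell'}$ lies under $q_{\ell y}$ if $y\in\ell'$, and is orthogonal to $q_{\ell y}$ otherwise. So the $e_{\ell\ell'}$ are mutually orthogonal as $\ell'$ varies. By \eqref{eq: line} their sum is $1$. Consequently
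\begin{equation}\label{eq: pencil}
q_{\ell y}=\sum_{\ell'\ni y}e_{\ell\ell'}.
\end{equation}
Two points lie on only one line. So Lemma \ref{lem: commute} shows that $q_{xy}$ commutes with $e_{\ell\ell'}$ whenever $x\in\ell$.

\emph{Step 2: perspectivities.} Let $c\notin\ell$, $c'\notin\ell'$ and $s=q_{cc'}e_{\ell\ell'}$. Let $x\in\ell$ and let $m'$ be a line through $c'$. We claim that
\begin{equation}\label{eq: persp}
e_{cx,\,m'}\,s=\begin{cases}s\,q_{xy}&\text{if }m'\cap\ell'=\{y\},\\ 0&\text{if }m'\cap\ell'=\emptyset.\end{cases}
\end{equation}
Indeed, $s=\sum_{y\in\ell'}q_{cc'}q_{xy}e_{\ell\ell'}$. By \eqref{eq: line} and Step 1, the term indexed by $y$ equals $sq_{xy}$ and has range under $e_{cx,\,c'y}$. This gives \eqref{eq: persp}.

It follows that $e_{cx,\,m'}ss^*$ is self-adjoint. In other words,
\begin{equation}\label{eq: central}
q_{cc'}e_{\ell\ell'}q_{cc'}\ \text{ commutes with }\ e_{mm'}
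\end{equation}
for every line $m$ through $c$ that meets $\ell$ and every line $m'$ through $c'$. This is also true when $c'\in\ell'$, since then $q_{cc'}e_{\ell\ell'}=0$.

\emph{Step 3: commutation along a line.} Fix $\ell,\ell'$ and write $e=e_{\ell\ell'}$. Let $\mathcal A$ be the von Neumann algebra with unit $e$ generated by the projections $eq_{xy}$, $x\in\ell$, $y\in\ell'$. Fix $y_0\in\ell'$ and put $r_x=eq_{xy_0}$ for $x\in\ell$. These projections are orthogonal with sum $e$. We show that they are central in $\mathcal A$.

Fix $c\notin\ell$ and let $\Pi$ be the plane spanned by $c$ and $\ell$. For $c'\notin\ell'$ put $s_{c'}=q_{cc'}e$, so that $\sum_{c'}s_{c'}^*s_{c'}=e$. For $u\in\Pi$ define
\[
F_u=\sum_{c'\notin\ell'}s_{c'}^*\,q_{uy_0}\,s_{c'}\geq0 .
\]
Note that $F_c=0$. Let $x\in\ell$. In the expansion \eqref{eq: pencil} of $q_{cx,\,y_0}$, only the line $c'y_0$ contributes to the product with $s_{c'}$. So \eqref{eq: persp} gives $q_{cx,\,y_0}s_{c'}=s_{c'}q_{xy_0}$, and hence
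\begin{equation}\label{eq: radial}
\sum_{u\in cx\setminus\{c\}}F_u=r_x .
\end{equation}

Next let $k\subset\Pi$ be a line avoiding $c$. By \eqref{eq: pencil},
\[
Z_k:=\sum_{u\in k}F_u=\sum_{c'\notin\ell'}\ \sum_{k'\ni y_0}s_{c'}^*\,(q_{cc'}e_{kk'}q_{cc'})\,s_{c'} .
\]
Let $x\in\ell$ and $y\in\ell'$. The line $cx$ meets $k$, so by \eqref{eq: central} the middle factor commutes with $e_{cx,\,c'y}$. By \eqref{eq: persp}, the product of each summand with $q_{xy}$ is then self-adjoint. Thus $Z_k$ commutes with $\mathcal A$. By \eqref{eq: radial}, we also have $Z_kr_x=r_xZ_k=F_u$, where $u$ is the point $k\cap cx$.

Now let $x_1\neq x_2$ in $\ell$ and let $b\in r_{x_1}\mathcal Ar_{x_2}$. Take any $u_i\in cx_i\setminus\{c\}$. The line $k=u_1u_2$ avoids $c$, so
\[
F_{u_1}b=Z_kb=bZ_k=bF_{u_2}.
\]
Hence $F_{u_1}b$ does not depend on $u_1$. By \eqref{eq: radial}, the sum of these infinitely many equal terms is $b$. So $b=0$, and the $r_x$ are central in $\mathcal A$.

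Since $y_0$ was arbitrary, $\mathcal A$ is abelian. By \eqref{eq: line}, each product $q_{x_1y_1}q_{x_2y_2}$ with $x_1\neq x_2$ and $y_1\neq y_2$ is a product of two projections in one of the algebras $\mathcal A$. It is therefore self-adjoint. Entries in a common row or column commute trivially.
\end{proof}

\subsection{Proof of Theorem \ref{thm: taut}}

We first translate intertwining into the language of $\beta$-families. The following lemma does not involve $\alpha$.

\begin{lemma}\label{lem: dictionary}
Let $\cM=B(\ell^2G)\ovt N$ and $\beta$ be as in \eqref{eq: standard}. Let $z\in L(G)\ovt N$ be a projection and $A\subset z(L(G)\ovt N)z$ a von Neumann subalgebra. Suppose that $A\prec L(\Gamma_i)\ovt N$ inside $L(\GG)\ovt N$. Then $A'\cap z\cM z$ contains a $\beta$-family on $V$ whose sum is a non-zero projection.
\end{lemma}

\begin{proof}
For vertices $w,w'$, let $1_{w,w'}\in\ell^\infty(G)\otimes1$ be the indicator of $\{g\in G:gw=w'\}$. It is fixed by $\beta(G_w)$ and has finite $\Tr_{G_w}$-trace. For $u=\sum_gu_g\otimes y_g\in L(G)\ovt N$ we have
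\[
\Tr_{G_w}(1_{w,w'}\,u\,1_{w,w}\,u^*)=\sum_{gw=w'}\|y_g\|_2^2 .
\]
By approximation, the elements $x_j,y_j$ in Popa's criterion may be taken of the form $u_\gamma\otimes1$ with $\gamma\in\GG$. Each set $\gamma\Gamma_i\gamma'$ consists of the elements sending one given vertex to another. So there are $\varepsilon>0$ and finitely many pairs $(w_j,w_j')$ with
\[
\sum_j\Tr_{G_{w_j}}(1_{w_j,w_j'}\,u\,1_{w_j,w_j}\,u^*)\geq\varepsilon\qquad\text{for all }u\in\mathcal U(A).
\]
Consider the closed convex hull of the vectors $(u1_{w_j,w_j}u^*)_j$ in the Hilbert space $\bigoplus_jL^2(\cM^{\beta(G_{w_j})})$. Its element of minimal norm is non-zero and $\mathcal U(A)$-invariant. This gives a vertex $w$ and a non-zero positive $d\in A'\cap z\cM z$, fixed by $\beta(G_w)$, with $\Tr_{G_w}(d)<\infty$.

By \eqref{eq: induce}, $h=\sum_{g\in G/G_w}\beta_g(d)$ is an integrable operator affiliated with $A'\cap z(L(G)\ovt N)z$. Choose a non-zero spectral projection $z'$ of $h$ on which $h$ is bounded and bounded below, and put $t=h^{-1/2}z'$. Set $c_{gw}=t\beta_g(d)t$, and $c_{w'}=0$ for $w'\notin Gw$. This family has sum $z'$.
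\end{proof}

Condition (i) of tautness holds for $\widetilde G$ by Lemma \ref{lem: orbits}(3). To prove (ii), fix a coupling $\cM$ of $G$.

\begin{lemma}\label{lem: magic}
There is a magic unitary $(p_{vw})_{v,w\in V}$ in $\cM$ with $\alpha_g\beta_h(p_{vw})=p_{gv,hw}$.
\end{lemma}

\begin{proof}
Fix $v$ and use \eqref{eq: standard}. Let $z\in L(G)\ovt N$ be any non-zero projection commuting with $a(G_v)$. We have
\[
L(\GG)\ovt N=(L(\Gamma_1)\ovt N)*_{L(\Sigma)\ovt N}(L(\Gamma_2)\ovt N).
\]
So Theorem \ref{thm: afp}(1) and Lemma \ref{lem: dictionary} apply to the algebra generated by $a(G_v)z$. They give a $\beta$-family of $\alpha(G_v)$-fixed elements whose sum is a non-zero subprojection of $z$. By exhaustion, there is such a family $(c_{vw})_{w\in V}$ with sum $1$.

Do this for one $v$ in each $G$-orbit and translate by $\alpha$. We obtain positive elements with
\[
\alpha_g\beta_h(c_{vw})=c_{gv,hw},\qquad\sum_wc_{vw}=1 .
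\]
By symmetry there are positive elements $d_{vw}$ with the same equivariance and $\sum_vd_{vw}=1$.

By \eqref{eq: finite}, Lemma \ref{lem: transport} applies to $x=c_{vw}^{1/2}$, $S=G_v$, $H=G_w$ and the family $(d_{v'w})_{v'}$. Together with Lemma \ref{lem: orbits}(2), it gives $c_{vw}d_{v'w}=0$ for $v'\neq v$. Hence $c_{vw}=c_{vw}d_{vw}$, and by symmetry $d_{vw}=d_{vw}c_{vw}$. So $c_{vw}=d_{vw}$ is a projection, which we call $p_{vw}$.
\end{proof}

\begin{lemma}\label{lem: closure}
Let $x=p_{v_1w_1}\cdots p_{v_kw_k}$ and suppose that $xp_{vw}\neq0$. Then $v$ has a finite $G_{v_1,\dots,v_k}$-orbit if and only if $w$ has a finite $G_{w_1,\dots,w_k}$-orbit.
\end{lemma}

\begin{proof}
Suppose that the orbit of $w$ is finite. Then $H=G_{w_1,\dots,w_k,w}$ has finite index in $G_{w_1,\dots,w_k}$. So $\Tr_H(x^*x)<\infty$ by \eqref{eq: induce} and \eqref{eq: finite}. Apply Lemma \ref{lem: transport} with $S=G_{v_1,\dots,v_k}$ and the family $(p_{v'w})_{v'}$. The converse is the mirror statement.
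\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: taut}]
\emph{Step 1: adjacency is preserved.} Let $v,v'$ be adjacent and suppose that $x=p_{vw}p_{v'w'}\neq0$. Then $w\neq w'$. Suppose that a vertex $w''$ lies strictly between $w$ and $w'$. It is fixed by $G_{w,w'}$. By Lemmas \ref{lem: closure} and \ref{lem: orbits}(2), $xp_{uw''}=0$ for $u\notin\{v,v'\}$. Also $xp_{v'w''}=0$. Hence $x=xp_{vw''}$, and
\[
xx^*=xp_{vw}=xp_{vw''}p_{vw}=0,
\]
a contradiction. So $w$ and $w'$ are adjacent. The mirror statement holds as well.

Two distinct vertices of a tree have at most one common neighbour. So by Lemma \ref{lem: commute}, $p_{vw}$ and $p_{v'w'}$ commute whenever $v$ and $v'$ are adjacent.

\emph{Step 2: the links.} Fix $v,w$. By Step 1, the elements
\[
q_{xy}=p_{vw}p_{xy},\qquad x\in\Lk(v),\ y\in\Lk(w),
\]
form a magic unitary in $p_{vw}\cM p_{vw}$. It satisfies \eqref{eq: collinear} by Lemmas \ref{lem: closure} and \ref{lem: orbits}(1). By Proposition \ref{prop: ftpg}, the $q_{xy}$ generate an abelian algebra $L^\infty(\Omega)$. At almost every point of $\Omega$ they define a bijection $\Lk(v)\to\Lk(w)$ that preserves collinearity in both directions. This bijection is induced by a unique element of the countable group $\widetilde G$ sending $v$ to $w$.

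Letting $w$ vary, we conclude that for each $v$ the projections
\[
P^v_\gamma=\bigwedge_{x\in\{v\}\cup\Lk(v)}p_{x,\,\gamma^{-1}x},\qquad\gamma\in\widetilde G,
\]
form a partition of unity. They satisfy $\alpha_g\beta_h(P^v_\gamma)=P^{gv}_{g\gamma h^{-1}}$.

\emph{Step 3: independence of $v$.} Let $v,v'$ be adjacent. For $\delta\in\widetilde G$ put
\[
m(\delta)=\sum_{\gamma\in\widetilde G/G}\Tr\big(P^v_\gamma P^{v'}_{\delta\gamma}P^v_\gamma\big).
\]
The summands depend only on the coset $\gamma G$. The sum of the $P^v_\gamma$ over coset representatives is a fundamental domain for $\beta$, so $\sum_\delta m(\delta)=\Tr(f)<\infty$.

If $P^v_\gamma P^{v'}_{\delta\gamma}\neq0$, then $\gamma^{-1}$ and $(\delta\gamma)^{-1}$ agree at $v$, so $\delta$ fixes $v$. Applying $\alpha$ shows that $m$ is invariant under conjugation by $G_{v,v'}$. By Lemma \ref{lem: orbits}(3), $m(\delta)=0$ for $\delta\neq e$. Therefore $P^v_\gamma=P^{v'}_\gamma$ for all $\gamma$.

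The tree is connected, so $P_\gamma=P^v_\gamma$ does not depend on $v$. This is the required partition of unity.
\end{proof}

\section{Regular subalgebras}\label{sec: regular}

Let $G\in\cC_n$ and put
\[
M=L(G)\subset\widetilde M=L(\GG)=L(\Gamma_1)*_{L(\Sigma)}L(\Gamma_2).
\]
By Lemma \ref{lem: orbits}(3), $L(G_v)'\cap\widetilde M=\C$ for every $v$. In particular $M$ is a II$_1$ factor and $M'\cap\widetilde M=\C$. Intertwining and relative amenability are understood inside $\widetilde M$ in the next statement. Its part (1) adapts an argument of Houdayer, Popa and Vaes \cite{hpv}.

\begin{proposition}\label{prop: commutant}
Let $A\subset M$ be diffuse and regular in $M$. Then:
\begin{itemize}
\item[(1)] $A\not\prec L(\Gamma_i)$ for $i=1,2$;
\item[(2)] $A'\cap M$ is finite dimensional.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Suppose that $A\prec L(\Gamma_i)$. Lemma \ref{lem: dictionary} with $N=\C$ gives a non-zero $\beta$-family $(c_w)_{w\in V}$ in $A'\cap B(\ell^2G)$. By Lemma \ref{lem: orbits}(4), there are vertices $w_1,\dots,w_k$ with $c_{w_j}\neq0$ and $G_{w_1,\dots,w_k}=\{e\}$.

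For each $j$, consider the supremum of the supports of the operators $uc_{w_j}u^*$, $u\in\cN_M(A)$. It commutes with $M$ and with $\rho(G_{w_j})$, so it lies in $\rho(G)''\cap\rho(G_{w_j})'=\C$. Hence it equals $1$. We can therefore choose $t_1,\dots,t_k\in\cN_M(A)$ successively so that
\[
x=(t_1c_{w_1}t_1^*)\cdots(t_kc_{w_k}t_k^*)\neq0 .
\]
Each $(t_jc_wt_j^*)_w$ is a $\beta$-family commuting with $A$. By \eqref{eq: finite}, $x$ is a Hilbert--Schmidt operator. So $A$ preserves a non-zero finite dimensional eigenspace of $x^*x$. This is impossible for a diffuse algebra.

(2) First note that $M$ is not amenable relative to $L(\Sigma)$. Otherwise, restricting the central state to $\ell^\infty(\GG/\Sigma)$ gives a $G$-invariant mean on the edges of the tree. By property (T), $G_v$ then has a finite orbit of edges, contrary to Lemma \ref{lem: orbits}(2). Also $M\not\prec L(\Gamma_i)$ by (1).

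Since $\cN_{\widetilde M}(A)''\supset M$, these two facts and (1) exclude all three conclusions of Theorem \ref{thm: afp}(2). So $A$ is not amenable relative to $L(\Sigma)$.

Let $z$ be the largest central projection of $A'\cap\widetilde M$ such that $Az$ is amenable relative to $L(\Sigma)$. It commutes with $\cN_M(A)$, so $z\in M'\cap\widetilde M=\C$. Thus $z=0$.

Now Theorem \ref{thm: afp}(3) and (1) give $A'\cap\widetilde M\prec L(\Gamma_i)$ for some $i$. Hence $A'\cap M\prec L(\Gamma_i)$. The algebra $A'\cap M$ is regular in $M$, so by (1) it is not diffuse. By Lemma \ref{lem: regular}(1) it is finite dimensional.
\end{proof}

\begin{theorem}\label{thm: regular}
Let $G\in\cC_n$ and let $B\subset L(G)$ be regular. Then $B$ is commensurable with $L(K)$ for some $K\lhd G$. If $K'$ is another such normal subgroup, then $K\cap K'$ has finite index in both $K$ and $K'$.
\end{theorem}

\begin{proof}
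If $B$ is finite dimensional, take $K=\{e\}$. Otherwise $B$ is diffuse, and $B'\cap M$ is finite dimensional by Proposition \ref{prop: commutant}. Let $B_2\supset B$ be given by Lemma \ref{lem: regular}(2). Then $M=B_2\rtimes\Lambda$, where $\Lambda$ is the Weyl group of $B_2$.

By Theorems \ref{thm: taut} and \ref{thm: crossed}, there are $K\lhd G$ and a non-zero $L(K)$-$B_2$-subbimodule of $L^2(M)$ of finite dimension on both sides. Since $B_2$ is a finitely generated $B$-module, this bimodule also has finite dimension over $B$.

For uniqueness, we have $L(K)\prec B$ and $B\prec L(K')$ inside $M$. As $B$ is regular in the factor $M$, the second relation holds for $Bz$ for every non-zero projection $z\in B'\cap M$. So the two relations compose to give $L(K)\prec L(K')$; see \cite[Lemma 2.4]{dhi} for both facts. Popa's criterion, applied to the unitaries $u_g$, $g\in K$, shows that $K$ has finite image in $G/K'$. The same holds with $K$ and $K'$ exchanged.
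\end{proof}

\begin{corollary}
Let $G\in\cC_n$.
\begin{itemize}
\item[(1)] If $L(G)\cong L(\Lambda)$ for any group $\Lambda$, then $\Lambda\cong G$.
\item[(2)] The map $K\mapsto L(K)$ is a bijection between
\begin{itemize}
\item the normal subgroups $K\neq\{e\}$ such that $G/K$ has no non-trivial finite normal subgroup, and
\item the unitary conjugacy classes of irreducible regular subfactors of $L(G)$ whose Weyl group has no non-trivial finite normal subgroup.
\end{itemize}
The Weyl group of $L(K)$ is $G/K$.
\end{itemize}
\end{corollary}

\begin{proof}
(1) The group $\Lambda$ is ICC, so Theorem \ref{thm: crossed}(2) applies with $B=\C$.

(2) A non-trivial normal subgroup $K$ of the ICC group $G$ is infinite. By Proposition \ref{prop: commutant}, $L(K)'\cap M$ is a finite dimensional conjugation invariant subspace of $\ell^2(G)$, so it equals $\C$. Hence $L(K)$ is an irreducible regular subfactor with Weyl group $G/K$.

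The map is onto by Theorem \ref{thm: crossed}(2). If $L(K)$ and $L(K')$ are conjugate, then $KK'/K$ and $KK'/K'$ are finite by Theorem \ref{thm: regular}. They are therefore trivial, so $K=K'$.
\end{proof}

\section{More questions}\label{sec: questions}

Theorem \ref{thm: crossed} applies to every taut group. Our proof of tautness, however, uses both the tree and the projective geometry of its links, and Theorem A is established only for the classes $\cC_n$.

\begin{question}
Is there a non-elementary hyperbolic group $G$ for which every regular subalgebra of $L(G)$ is commensurable with some $L(K)$, $K\lhd G$?
\end{question}

Commensurated subgroups give subalgebras that are only quasi-regular. For these, the basic construction no longer provides a fundamental domain of finite trace, and the method of Section \ref{sec: taut} does not apply.

\begin{question}
Let $G\in\cC_n$. Is every irreducible quasi-regular subfactor of $L(G)$ commensurable with $L(K)$ for a commensurated subgroup $K<G$?
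\end{question}

\end{document}
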